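\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\Ql{\bar{\mathbb{Q}}_\ell}
\def\Qp{\bar{\mathbb{Q}}_p}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}
\def\db{\bar{\partial}}

\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\tr}{tr}

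\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{qtn}{Question}

\title{Shafarevich maps and reduction modulo almost all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a smooth complex projective variety whose fundamental group has a big complex linear representation. We prove that almost every reduction of $X$ to positive characteristic carries an $\ell$-adic local system with infinite monodromy on all curves outside a proper closed subset. In particular, almost all reductions of $X$ are non-uniruled. More generally, the linear Shafarevich map of any smooth projective variety commutes with reduction modulo almost all primes.
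\end{abstract}

\section{Introduction}

Campana \cite{Cam94} and Koll\'ar \cite{Kol93} attached to every smooth complex projective variety a rational fibration, the Shafarevich map, which contracts the subvarieties through a very general point that the fundamental group does not see. Koll\'ar asked how this map varies in families \cite[18.4]{Kol95}. Over a disc, de Oliveira, Katzarkov and Ramachandran conjectured that if it is birational for one fibre, then it is birational for the nearby fibres \cite{dOKR}. Deng, Mese and Wang proved this in the presence of a big linear representation \cite{DMW}.

In this paper we study Koll\'ar's question for arithmetic families. By a \emph{curve} in a variety we mean a non-constant morphism from a connected smooth projective curve.

\begin{definition*}
Let $\cL$ be a complex or $\ell$-adic local system on a smooth projective variety $X$ over an algebraically closed field. A curve $\gamma\colon C\to X$ is $\cL$-small if $\gamma^*\cL$ has finite monodromy. Over $\bC$, the local system $\cL$ is big if all $\cL$-small curves lie in a countable union of proper closed subvarieties of $X$.
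\end{definition*}

A smooth complex projective variety $X$ has a smooth projective model $\cX$ over a finitely generated subring $R\subset\bC$. For a closed point $s\in\Spec R$, let $p$ be its residue characteristic and $X_{\bar s}$ the geometric fibre. A property holds for \emph{almost all} $s$ if it holds at the closed points of a dense open subset. For a variety over a number field, this means at all but finitely many primes.

\begin{qtn}
Assume that $X$ carries a big local system. Does the same hold for $X_{\bar s}$, for almost all $s$? In particular, is $X_{\bar s}$ non-uniruled for almost all $s$?
\end{qtn}

Spreading out does not answer this, since the degrees of the curves involved need not be bounded as $s$ varies. In fact non-uniruledness does not spread out: the Fermat surface of degree $d\geq5$ is of general type, and it is unirational modulo every prime $p\equiv-1\pmod d$ \cite{SK}. Nor does the absence of small curves (Remark \ref{quaternionic}).

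The question is easy when $X$ has maximal Albanese dimension. For surfaces it is related to the theorem of Siu and Beauville, which is used in \cite{vDdB} to lift fibrations over curves. For Shimura varieties one has the density of the $\mu$-ordinary locus, proved for large $p$ in all types in \cite{BST}. Cohomological obstructions to uniruledness in characteristic $p$ are developed in \cite{RW,Sawin,Pat}. To apply them to the reductions of a fixed variety one needs information on Frobenius. Thus Patakfalvi \cite{Pat} obtains a dense set of non-uniruled reductions of an $n$-fold with $h^n(\cO_X)>h^{n-1}(\cO_X)$, assuming the weak ordinarity conjecture. For an arbitrary variety with a big local system, even the existence of a dense set of non-uniruled reductions was, as far as we know, open.

We answer the question affirmatively.

\begin{thmintro}\label{main}
Let $X$ be a smooth complex projective variety of positive dimension which carries a big complex local system. There is a prime $\ell$ such that, for almost all $s$, there exist a lisse $\Ql$-sheaf $\cF_s$ on $X_{\bar s}$ and a closed subset $B_s\subsetneq X_{\bar s}$ containing every $\cF_s$-small curve.

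In particular, $B_s$ contains all the rational curves of $X_{\bar s}$, and $X_{\bar s}$ is not uniruled, even inseparably.
\end{thmintro}

The given local system need not be semisimple, rigid or of geometric origin. The sheaf $\cF_s$ is in general not its specialization.

For an arbitrary $X$, let $\sh\colon X\dashrightarrow\Sh$ be the \emph{linear Shafarevich map}. It contracts a curve through a very general point exactly when this curve is small for all complex local systems (see \S\ref{general case}).

\begin{thmintro}\label{general}
Let $X$ be a smooth complex projective variety. For almost all $s$ there is a dense open subset $O_s\subset X_{\bar s}$ such that, for a curve meeting $O_s$, the following are equivalent:
\begin{enumerate}
\item it is contracted by the reduction of $\sh$;
\item it is small for every lisse $\Ql$-sheaf on $X_{\bar s}$ and every $\ell\neq p$.
\end{enumerate}
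\end{thmintro}

Both theorems can fail at a prime of good reduction (Proposition \ref{example}), so the words ``almost all'' are needed. We say nothing about the part of $\pi_1(X)$ that linear representations do not detect.

The proof rests on the following statement in characteristic zero, which expresses the bigness of a local system by a finite amount of data.

\begin{thmintro}[{see Theorem \ref{big divisor}}]\label{structure}
Let $X$ be as in Theorem \ref{main}. After a finite \'etale cover and a birational modification, $X$ has a big divisor class which is a sum of
\begin{itemize}
\item a cup product of classes in $\HH^1(X,V)$ and $\HH^1(X,V^\vee)$, for a semisimple local system $V$, and
\item Chern classes of Griffiths line bundles of rigid local systems.
\end{itemize}
\end{thmintro}

A divisor of the first kind has degree zero on small curves for topological reasons. For those of the second kind we construct, for almost all $s$, a non-zero Hasse invariant which cannot have isolated zeros on a small curve (Theorem \ref{Hasse}).

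Several techniques are taken from earlier work. The proof of Theorem \ref{structure} first produces a fibration on whose fibres the local systems have finitely many restrictions, and then uses period maps with discrete monodromy. This is the scheme of the constructions of Shafarevich morphisms by Eyssidieux \cite{Eys} and Brunebarbe \cite[\S9]{Bru}. The use of spectral forms is due to Zuo \cite{Zuo}, and the reduction of the unipotent part to an Albanese map appears in \cite{EKPR}. Cup products of twisted classes were used by Reznikov \cite{Rez} to study the second cohomology of K\"ahler groups. The counting arguments of \S\ref{Hasse section} are adapted from Esnault and Groechenig \cite{EG18,EG20}.

\section{Specialization of local systems}\label{specialization}

Smooth projective varieties are always connected. By Chevalley's theorem, the conclusions of Theorems \ref{main} and \ref{general} are not affected by enlarging $R$. So we may assume that $R$ is smooth over $\bZ$ and that any given finite collection of varieties, morphisms and bundles is defined over $R$.

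For each closed point $s$, choose a strict henselization $R_{\bar s}$ of $R$ at $s$ and an $R$-embedding $R_{\bar s}\subset\bC$. We obtain a homomorphism with dense image
\[
\pi_1(X)\longrightarrow\pi_1^{\mathrm{et}}(\cX_{R_{\bar s}})=\pi_1^{\mathrm{et}}(X_{\bar s}),
\]
through which every finite quotient of $\pi_1(X)$ of order prime to $p$ factors \cite[X, 3.9]{SGA1}. It is functorial in $\cX$.

Let $\iota\colon\bC\to\Ql$ be a field isomorphism. Through $\iota$, a lisse $\Ql$-sheaf on $X_{\bar s}$ defines a complex local system on $X$. This functor is fully faithful and preserves irreducibility. Call a complex local system $\cM$ \emph{$\iota$-integral} if $\iota$ sends its monodromy group to a bounded subgroup of $\GL_r(\Ql)$. The closure of this subgroup is then virtually pro-$\ell$. Hence, for almost all $s$, the local system $\cM$ comes from a lisse sheaf $\cM_s$ on $X_{\bar s}$, which extends to $\cX_{R_{\bar s}}$.

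Every $\cM$ is $\iota$-integral for some $\ell$ and $\iota$. Indeed, by Noether normalization its matrix entries are integral over a polynomial ring $\bZ[1/m][t_1,\dots,t_d]\subset\bC$. It suffices to take $\ell\nmid m$ and to send the $t_i$ to algebraically independent elements of $\bZ_\ell$.

\begin{defn}
Let $W_X\subset\HH^2(X,\bC)$ be the set of classes $\langle\alpha\cup\beta\rangle$, where $V$ is a semisimple complex local system of any rank, $\alpha\in\HH^1(X,V)$ and $\beta\in\HH^1(X,V^\vee)$.
\end{defn}

Direct sums show that $W_X$ is a vector subspace.

\begin{lem}\label{degree zero}
Let $D$ be a line bundle on $X$ with $c_1(D)\in W_X$. There are a local system $\cM$ and an $\iota$ for which it is integral such that, for almost all $s$, the bundle $D$ has degree zero on every $\cM_s$-small curve of $X_{\bar s}$.
\end{lem}

\begin{proof}
Write $c_1(D)=\langle\alpha\cup\beta\rangle$. The classes $\alpha$ and $\beta$ define extensions of $\bC$ by $V$ and by $V^\vee$. Let $\cM$ be the direct sum of the two extensions, and choose $\iota$ as above. For almost all $s$ the extensions come from $\cX_{R_{\bar s}}$. By smooth and proper base change, the map $\HH^2(\cX_{R_{\bar s}},\Ql)\to\HH^2(X,\Ql)$ is bijective. So the relation $c_1(D)=\langle\alpha\cup\beta\rangle$ holds on $\cX_{R_{\bar s}}$, after trivializing the Tate twist, and therefore on $X_{\bar s}$. On a small curve both extensions split, so both classes vanish.
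\end{proof}

\begin{lem}\label{push}
Let $\pi\colon Y'\to Y$ be a composition of finite \'etale morphisms and birational morphisms between smooth projective varieties over an algebraically closed field. Let $\cF$ be a lisse $\Ql$-sheaf on $Y'$. Then $\pi_*\cF$ is lisse, and every $\pi_*\cF$-small curve of $Y$ is dominated by an $\cF$-small curve of $Y'$.
\end{lem}

\begin{proof}
The birational morphisms induce isomorphisms of fundamental groups \cite[X, 3.4]{SGA1}. So $\pi_*\cF$ is lisse and $\cF$ is a quotient of $\pi^*\pi_*\cF$. Any curve of $Y'$ dominating the given one will do.
\end{proof}

\section{Harmonic one-forms}

We recall some facts from \cite[\S\S1--2]{Sim92}. A semisimple local system $V$ on a smooth complex projective variety $X$ has a harmonic metric $h$. Its flat connection decomposes as
\[
D=D'+D'',\qquad D'=\partial+\bar\theta,\qquad D''=\db+\theta,
\]
where $\partial+\db$ is unitary, $\theta$ is the Higgs field and $\bar\theta$ is its adjoint. These data are compatible with pull-backs, duals and tensor products. The operators $D'$ and $D''$ have square zero and anticommute, and $D$, $D'$, $D''$ have the same harmonic forms. A $D''$-closed and $D'$-exact form lies in the image of $D'D''$; this is the principle of two types. By the K\"ahler identities, a one-form is harmonic if and only if it is killed by $D'$ and $D''$. In particular harmonic one-forms pull back to harmonic one-forms.

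From now on, a \emph{harmonic form} is a harmonic one-form with values in some semisimple local system. Write it $\alpha=a+b$, with $a$ of type $(1,0)$ and $b$ of type $(0,1)$. Harmonicity reads
\begin{equation}\label{harmonic}
\theta a=\db b=\partial a=\bar\theta b=0,\qquad \db a+\theta b=0,\qquad \bar\theta a+\partial b=0.
\end{equation}
For $|t|=1$, the operator $\partial+\db+t\theta+\bar t\bar\theta$ is the flat connection of a semisimple local system $V_t$ with harmonic metric $h$. By \eqref{harmonic}, the form $ta+b$ is harmonic for $V_t$.

If $a_j$ and $b_j$ are the coordinates of $a$ and $b$ in a local unitary frame, we set
\[
\omega_\alpha=i\sum_j\left(a_j\wedge\bar a_j+\bar b_j\wedge b_j\right).
\]
This is a global semipositive $(1,1)$-form. Its kernel at a point is the complex subspace of the tangent space on which $a$ and $b$ both vanish. Note that $\omega_{\alpha\oplus\beta}=\omega_\alpha+\omega_\beta$.

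\begin{prop}\label{W Hodge}
The space $W_X$ is the complexification of a rational sub-Hodge structure of $\HH^2(X,\bQ)$. For every harmonic form $\alpha$, the form $\omega_\alpha$ is closed and its class lies in $W_X$.
\end{prop}

\begin{proof}
The group $\Aut(\bC)$ acts on the coefficients of local systems and preserves semisimplicity. So it preserves $W_X$, which is therefore defined over $\bQ$.

Let $\alpha=a+b$ and $\beta=a'+b'$ be harmonic, with values in $V$ and $V^\vee$. The form $w=\langle\alpha\wedge\beta\rangle$ is killed by $\partial$ and $\db$, so its components $w^{2,0}$, $w^{1,1}$, $w^{0,2}$ are closed. Using $V_t$, we see that $W_X$ contains the class of
\[
\langle(ta+b)\wedge(ta'+b')\rangle=t^2w^{2,0}+tw^{1,1}+w^{0,2}
\]
whenever $|t|=1$. Hence it contains the class of each component.

Finally, $h$ identifies $V^\vee$ with the complex conjugate of $V_{-1}$. So we may take for $\beta$ the conjugate of $a-b$, and then $w^{1,1}=-i\omega_\alpha$.
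\end{proof}

\begin{lem}\label{nilpotent}
Let $V$ be a semisimple local system with Higgs field $\theta$. There is a harmonic form $\alpha$ such that $\theta(v)$ is nilpotent for every $v\in\ker\omega_\alpha$.
\end{lem}

\begin{proof}
The $\End V$-valued form $\theta$ is $D''$-closed. Write $\theta=\alpha+D''u$ with $\alpha$ harmonic. The $(1,0)$-part of $\alpha$ is $\theta-[\theta,u]$. If it vanishes on $v$, then $\theta(v)=[\theta(v),u]$, so $\tr\theta(v)^m=0$ for all $m\geq1$.
\end{proof}

The next two lemmas will take care of local systems that are not semisimple.

\begin{lem}\label{P_Y}
Let $f\colon Y\to X$ be a morphism from a smooth projective variety. Let $P_Y\subset\HH^1(Y,\bC)$ be spanned by the coordinates of the classes $f^*\alpha$, where $\alpha\in\HH^1(X,V)$ and $V$ is a semisimple local system with $f^*V$ trivial. Then $P_Y$ comes from a rational sub-Hodge structure. Its holomorphic forms vanish on every tangent vector lying in the kernels of all the $f^*\omega_\alpha$.
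\end{lem}

\begin{proof}
The space $P_Y$ is stable under $\Aut(\bC)$. If $f^*V$ is trivial, then $f^*h$ is constant and $f^*\theta=0$. So $f^*V_t$ is trivial as well, and $P_Y$ contains the coordinates of $f^*(ta+b)$ for $|t|=1$. Thus $P_Y$ is a sub-Hodge structure, and $P_Y^{1,0}$ is spanned by the coordinates of the forms $f^*a$.
\end{proof}

\begin{lem}[{Compare with \cite[\S3]{Sim92}}]\label{unipotent}
Let $\cL$ be a local system on $X$ with semisimplification $V$, and let $\gamma\colon C\to X$ be a curve. If the map $\HH^1(X,\End V)\to\HH^1(C,\gamma^*\End V)$ is zero, then $\gamma^*\cL\simeq\gamma^*V$.
\end{lem}

\begin{proof}
Choose a smooth splitting of a Jordan--H\"older filtration of $\cL$. Then $V=\bigoplus V^i$, and the connection of $\cL$ is $D+\sum_{j\geq1}\xi_j$, where $\xi_j$ is a one-form with values in $\bigoplus_i\Hom(V^i,V^{i-j})$. Flatness means that
\begin{equation}\label{MC}
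D\xi_j=-\sum_{0<i<j}\xi_i\wedge\xi_{j-i}.
\end{equation}

We first arrange that $D'\xi_j=0$ for all $j$. Suppose that this holds in degrees less than $j$. By \eqref{MC}, the form $D'\xi_j$ is $D''$-closed. The principle of two types gives $D'\xi_j=D'D''u=D'Du$ for a section $u$ of $\bigoplus_i\Hom(V^i,V^{i-j})$. Conjugation by $1+u$ replaces $\xi_j$ by $\xi_j-Du$ and leaves the earlier terms unchanged.

Now write $\xi_j=\alpha_j+D'u_j$ with $\alpha_j$ harmonic. The form $\gamma^*\alpha_j$ is harmonic and exact, hence zero. So $\gamma^*\xi_j$ is $D'$-exact. If $\gamma^*\xi_i=0$ for $i<j$, then $\gamma^*\xi_j$ is also $D''$-closed by \eqref{MC}. Being a one-form, it vanishes by the principle of two types. By induction all the $\gamma^*\xi_j$ are zero.
\end{proof}

\section{The fibration defined by harmonic forms}

\begin{prop}\label{fibration}
After replacing $X$ by a smooth birational modification, there exist a surjective morphism $\sigma\colon X\to T$ with connected fibres, a harmonic form $\alpha_0$, and a non-empty classically open subset $\Omega\subset X$ with the following properties. Put $\omega=\omega_{\alpha_0}$, and let $T^\circ$ be a smooth dense open subset of $T$ over which $\sigma$ is smooth.
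\begin{enumerate}
\item At every point of $\Omega$, the kernel of $\omega$ is contained in $\ker d\sigma$, and in $\ker\omega_\alpha$ for every harmonic form $\alpha$.
\item Let $Z$ be a fibre of $\sigma$ over $T^\circ$. For every $r$, the restrictions to $Z$ of the semisimple local systems of rank $r$ on $X$ fall into finitely many isomorphism classes.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k$ be the largest rank of a form $\omega_\alpha$ at a point of $X$. Choose $\omega=\omega_{\alpha_0}$ which attains this rank, and let $\Omega$ be the open set where it does. Since $\omega+\omega_\alpha$ has rank at most $k$, we have $\ker\omega\subset\ker\omega_\alpha$ on $\Omega$. If $k=n:=\dim X$, we take for $\sigma$ the identity. So assume that $k<n$.

Let $\cK\subset\bC(X)$ be the field of rational functions whose differential vanishes on $\ker\omega$ over a dense open subset of $\Omega$. It is algebraically closed in $\bC(X)$. After a modification of $X$, it is the function field of the base of a fibration $\sigma\colon X\to T$. The local systems and harmonic forms on the modification are pulled back from the original variety. So the first assertion holds, after removing from $\Omega$ a proper algebraic subset.

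Let $V$ be a semisimple local system of rank $r$, with Higgs field $\theta$. We will show that $\theta$ is nilpotent along the fibres of $\sigma$. Let $\pi\colon\Sigma\to X$ be a desingularization of a splitting cover of the spectral variety of $\theta$. Thus $\pi$ is surjective and generically finite, and there are holomorphic one-forms $\varphi_1,\dots,\varphi_r$ on $\Sigma$ such that the eigenvalues of $(\pi^*\theta)(v)$ are the $\varphi_j(v)$. Consider
\[
P=\{\beta\in\HH^1(\Sigma,\bC)\ :\ \beta\cup\pi^*(w_1\cup\dots\cup w_k)=0\text{ for all }w_1,\dots,w_k\in W_X\}.
\]
By Proposition \ref{W Hodge}, it is defined over $\bQ$. Call a holomorphic one-form $\varphi$ on $\Sigma$ \emph{admissible} if, for every harmonic form $\alpha$ on $X$, it vanishes on $\ker\pi^*\omega_\alpha$ at every point where $\pi^*\omega_\alpha$ has rank $k$.

\smallskip
\emph{Admissible forms lie in $P$.} Represent $w_i$ by $\langle\alpha_i\wedge\beta_i\rangle$ with $\alpha_i$ and $\beta_i$ harmonic, and let $\alpha$ be the direct sum of all these forms. At a point $y\in\Sigma$, the $2k$-form $\pi^*\bigwedge_i\langle\alpha_i\wedge\beta_i\rangle$ factors through $T_y\Sigma/\ker\pi^*\omega_\alpha$. This space has real dimension at most $2k$. If its dimension is smaller, the $2k$-form vanishes. Otherwise an admissible $\varphi$ factors through the same space. In both cases the product with $\varphi$ is zero.

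\smallskip
\emph{The $(1,0)$-part $\varphi$ of a class in $P$ is admissible.} Since $[\omega_\alpha]\in W_X$ has type $(1,1)$, the form $\varphi\wedge\pi^*\omega_\alpha^k$ is exact. For a K\"ahler form $\kappa$ on $\Sigma$ we get
\[
\int_\Sigma i\varphi\wedge\bar\varphi\wedge\pi^*\omega_\alpha^k\wedge\kappa^{n-k-1}=0.
\]
The integrand is non-negative, so it vanishes everywhere. At a point where $\pi^*\omega_\alpha$ has rank $k$, this says that $\varphi$ vanishes on its kernel.

\smallskip
\emph{The $\varphi_j$ are admissible.} Let $\alpha'$ be the form given by Lemma \ref{nilpotent}. Where $\pi^*\omega_\alpha$ has rank $k$, its kernel is contained in that of $\pi^*\omega_{\alpha'}$, by maximality of $k$. The $\varphi_j$ vanish on the latter.

\smallskip
By the first two points, $P$ comes from a rational sub-Hodge structure, and $P^{1,0}$ is the space of admissible forms. Let $g\colon\Sigma\to A$ be the morphism to the corresponding quotient of the Albanese variety, so that $g^*\HH^0(A,\Omega^1_A)=P^{1,0}$. Then $dg$ vanishes on $\ker\pi^*\omega$ at the points above $\Omega$ where $\pi$ is \'etale.

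Let $u$ be the pull-back of a rational function on $g(\Sigma)$. The coefficients of its characteristic polynomial over $\bC(X)$ are the symmetric functions of its branches, so they lie in $\cK$. Hence $u$ is algebraic over $\cK$. It follows that $dg$ vanishes generically on $\ker d(\sigma\circ\pi)$, and by the third point so do the $\varphi_j$. By continuity, $\theta(v)$ is nilpotent for every $v$ tangent to a fibre $Z$ over $T^\circ$.

Consider now the restriction map $M_B(X,r)\to M_B(Z,r)$ between the affine moduli spaces of semisimple local systems. Its image is constructible, and consists of local systems whose Higgs field is nilpotent. These form a compact set, since the Hitchin map is proper and the Betti and Dolbeault moduli spaces are homeomorphic \cite[Theorems 6.11 and 7.18]{Sim94}. A relatively compact constructible subset of an affine variety is finite. (See \cite[\S6]{Bru} for the $p$-adic form of this last argument.)
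\end{proof}

\section{Rigid local systems and Hasse invariants}\label{Hasse section}

In this section $X$ and $Z$ are as in Proposition \ref{fibration}. Let $N$ be the image of $\pi_1(Z)$ in $\pi_1(X)$. It is a normal subgroup, independent of $Z$, because $\pi_1(\sigma^{-1}(T^\circ))$ surjects onto $\pi_1(X)$.

\subsection{Definitions}

Let $\cR_r$ be the set of isomorphism classes of local systems of rank $r$ on $X$ which have trivial determinant and are irreducible on $Z$.

\begin{lem}
The set $\cR_r$ is finite and stable under $\Aut(\bC)$. Each of its elements underlies a polarized complex variation of Hodge structure.
\end{lem}

\begin{proof}
If $U,U'\in\cR_r$ are isomorphic on $Z$, then $\Hom_N(U,U')$ is a character $\chi$ of $\pi_1(X)$, and $U'\simeq U\otimes\chi$. Taking determinants gives $\chi^r=1$. So finiteness follows from Proposition \ref{fibration}. Stability under $\Aut(\bC)$ is clear.

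The action of $\bC^*$ on Higgs bundles preserves $\cR_r$. A divisible group acts trivially on a finite set, and the fixed points of $\bC^*$ are variations of Hodge structure \cite[Corollary 4.2]{Sim92}.
\end{proof}

Since irreducibility on $Z$ is an open condition, the elements of $\cR_r$ are rigid among local systems with trivial determinant. For $U\in\cR_r$, let $(M_U,\nabla)$ be the associated algebraic flat bundle. Its Hodge filtration is unique up to a shift, and we normalize it by $\Fil^0=M_U\neq\Fil^1$. We set $Q_U=M_U/\Fil^1$.

\begin{thm}\label{Hasse}
Fix $r$, a prime $\ell$ and an isomorphism $\iota\colon\bC\to\Ql$. Let $\cM$ be the direct sum of the elements of $\cR_r$.
\begin{enumerate}
\item The local system $\cM$ is $\iota$-integral.
\item Let $U\in\cR_r$ be such that $Q_U$ has rank one. For almost all $s$, a positive power of $Q_U^{-1}$ has a non-zero section on $X_{\bar s}$ whose pull-back to any $\cM_s$-small curve vanishes either everywhere or nowhere.
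\end{enumerate}
\end{thm}

The proof occupies the next three subsections. The case $r=1$ is trivial. So we assume that $r\geq2$ and that $\cR_r$ is not empty; in particular $\dim Z>0$.

\subsection{Frobenius structures}

This subsection is a variant of \cite{EG20}. We give the argument because we need to know Frobenius modulo $p$.

Spread out over $R$ the subvariety $Z$, a polarization, and the $(M_U,\nabla,\Fil)$ for $U\in\cR_r$, with trivial determinants and locally free graded pieces. Choose $w$ such that $\Fil^{w+1}=0$ for all $U$. After shrinking $\Spec R$, every closed point $s$ satisfies the following conditions.
\begin{enumerate}
\item[(a)] We have $p>w+r+1$ and $p\neq\ell$.
\item[(b)] The Higgs bundles $\Gr M_U$ are slope stable of degree zero on $X_{\bar s}$ and on $Z_{\bar s}$, and they are pairwise non-isomorphic on $X_{\bar s}$.
\item[(c)] On $X_{\bar s}$, no non-zero $\nabla$-stable subsheaf of $M_U$ is contained in $\Fil^1$.
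\end{enumerate}
Indeed, (b) holds over $\bC$ by the Simpson correspondence, and it is an open condition. For (c), set $K_0=\Fil^1$ and let $K_{j+1}$ be the kernel of the $\cO$-linear map $K_j\to(M_U/K_j)\otimes\Omega^1$ induced by $\nabla$. Since $U$ is irreducible, the ranks decrease strictly until $K_j=0$. These kernels commute with base change on a dense open subset of $\cX$, which meets almost all fibres. A $\nabla$-stable subsheaf of $\Fil^1$ lies in every $K_j$, and (c) follows.

By (b), each $M_U$ is stable as a flat bundle on $X_{\bar s}$.

Fix $s$. Let $k$ be a finite extension of its residue field, with $q=p^f$ elements, where $f$ is divisible by $|\cR_r|!$. Let $\Lambda$ be the ring of Witt vectors of $k$, and $K=\Lambda[1/p]$. As $R$ is smooth over $\bZ$, we can lift $R\to k$ to an injection $R\to\Lambda$, by giving algebraically independent values to a system of \'etale coordinates. We then choose an $R$-embedding $K\subset\bC$. By the formal and rigid GAGA theorems, we do not distinguish between flat bundles on $\cX_\Lambda$ or $\cX_K$ and on the associated formal or rigid spaces.

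We recall Faltings' construction \cite[\S II]{Fal}. Let $F$ be the absolute Frobenius of $X_k$. The pull-backs of $M=M_U$ by local lifts of $F$ glue, by Taylor's formula, to a flat bundle $F^*M$ on $\cX_\Lambda$. By Griffiths transversality and (a), the lattice
\[
\Phi(M)=\sum_j p^{-j}F^*\Fil^j\ \subset\ F^*M[1/p]
\]
is preserved by the gluing maps and by the connection. Its reduction modulo $p$ is the inverse Cartier transform $C^{-1}(\Gr M_k)$; see \cite{OV,LSZ}. The inclusion $F^*M\subset\Phi(M)$ reduces to a map with kernel $F^*\Fil^1$, which is horizontal for the canonical connection of $F^*M_k$.

The functor $C^{-1}$ is an exact equivalence from nilpotent Higgs sheaves of level less than $p$ to flat sheaves whose $p$-curvature is nilpotent of level less than $p$ \cite[Theorem 2.8]{OV}. It commutes with restriction to $Z$, preserves ranks and multiplies degrees by $p$. So it preserves stability; compare \cite[\S5]{Langer}.

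\begin{lem}\label{permutation}
There is a permutation $\tau$ of $\cR_r$ such that $\Phi(M_U)\simeq M_{\tau U}$ as flat bundles on $\cX_\Lambda$.
\end{lem}

\begin{proof}
By (b), the reduction of $\Phi(M_U)$ is stable of degree zero on $X_{\bar s}$ and on $Z_{\bar s}$. A flat subbundle of $\Phi(M_U)$ on $Z_{\bar K}$ has degree zero, so it specializes to a $\nabla$-stable subsheaf of degree zero on $Z_{\bar s}$. Hence $\Phi(M_U)$ is irreducible on $Z_{\bar K}$. Its determinant on $\cX_K$ is $F^*\det M_U$, which is trivial. Therefore its base change to $\bC$ defines an element $\tau U$ of $\cR_r$.

The flat bundles $\Phi(M_U)$ and $M_{\tau U}$ are isomorphic over $\bC$, hence over $K$. Scale an isomorphism by a power of $p$ so that it is integral and non-zero modulo $p$. Its reduction is a non-zero map between stable flat bundles of the same rank and degree, so it is an isomorphism. Finally, $\tau$ is injective by (b) and the full faithfulness of $C^{-1}$.
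\end{proof}

In particular each $M_U$ has nilpotent $p$-curvature, so it is a crystal, and we have isogenies
\[
\phi_U\colon F^*M_U\subset\Phi(M_U)\simeq M_{\tau U}.
\]
As $\tau^f=1$, composing $f$ of them gives an isogeny $\psi_U\colon(F^f)^*M_U\to M_U$. Thus $(M_U,\psi_U)$ defines a convergent $F$-isocrystal on $X_k$, which is overconvergent because $X_k$ is proper. Extend the scalars from $K$ to $\Qp$, and multiply $\psi_U$ by a constant to make the determinant trivial. Let $\cE_U$ be the resulting object. For every finite extension $k'$ of $k$, it is irreducible on $Z_{k'}$, because the underlying connection is absolutely irreducible on $Z$.

\subsection{Companions}

Identify the algebraic closures of $\bQ$ in $\Qp$ and $\Ql$. We use the following result, which rests on the Langlands correspondences of L.~Lafforgue and Abe.

\begin{thm}[Abe--Esnault \cite{AE}, Kedlaya \cite{Ked}]\label{companions}
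Let $Y$ be a smooth connected variety over a finite field of characteristic $p\neq\ell$. An irreducible overconvergent $F$-isocrystal on $Y$ with determinant of finite order has a companion: an irreducible lisse $\Ql$-sheaf with the same characteristic polynomials of Frobenius at all closed points. These polynomials have algebraic coefficients. In either category, they determine an object up to semisimplification.
\end{thm}

Let $\cU_U$ be the companion of $\cE_U$. Its determinant is trivial. Theorem \ref{companions}, applied on $Z_{k'}$, shows that $\cU_U$ is irreducible on $Z_{k'}$ for every $k'$. Hence it is irreducible on $Z_{\bar s}$. By \S\ref{specialization}, its restriction to $X_{\bar s}$ defines an element $c(U)\in\cR_r$, which is $\iota$-integral.

The map $c$ is injective. Indeed, if $c(U)=c(U')$, then $\cU_U$ and $\cU_{U'}$ differ by a character of $\mathrm{Gal}(\bar k/k)$. Its order divides $r$, since the determinants are trivial. So they become isomorphic over a finite extension of $k$. By Theorem \ref{companions} the same holds for $\cE_U$ and $\cE_{U'}$, and therefore $U=U'$.

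Since $\cR_r$ is finite, $c$ is bijective. This proves the first assertion of Theorem \ref{Hasse}. It also shows that
\begin{equation}\label{sum}
\cM_s\simeq\bigoplus_{U\in\cR_r}\cU_U|_{X_{\bar s}}.
\end{equation}

\subsection{The Hasse invariant}

We work on $X_k$. For every $U\in\cR_r$, the reduction of $\phi_U$ induces an injection $F^*Q_U\to M_{\tau U}$. Consider the composite map
\[
u_U\colon F^*Q_U\longrightarrow M_{\tau U}\longrightarrow Q_{\tau U}.
\]
As in \cite{Ogus}, the point is that Frobenius is horizontal whereas the Hodge filtration is not. Let $Q'\subset Q_U$ be a non-zero coherent subsheaf. Since $F$ is flat, $F^*Q'$ is a non-zero subsheaf of $M_{\tau U}$. It is $\nabla$-stable, because it is preserved by the canonical connection of $F^*Q_U$. By (c), it is not contained in $\Fil^1$. In other words, $u_U(F^*Q')\neq0$. Applying this $f$ times, we find that the composite map
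\[
h_U\colon(F^f)^*Q_U\longrightarrow Q_U
\]
is not zero.

Assume now that $Q_U$ has rank one. The other bundles $Q_{\tau^iU}$ may have any rank. Then $h_U$ is a non-zero section of $Q_U^{-(q-1)}$.

Let $x$ be a closed point of $X_k$, of degree $e$. The Frobenius of the crystal $M_U$ at $x$ is induced by the $e$-th iterate of $\psi_U$. It preserves a lattice. Its reduction modulo $p$ kills $\Fil^1$, and acts on the fibre of $Q_U$ by the $e$-th iterate of $h_U$. Consequently:
\begin{equation}\label{unit}
h_U(x)\neq0\iff\text{some eigenvalue of Frobenius at $x$ is a $p$-adic unit.}
\end{equation}

Let $\gamma\colon C\to X_{\bar s}$ be an $\cM_s$-small curve. By \eqref{sum}, after replacing $C$ by a finite \'etale cover we may assume that $\gamma^*\cU_U$ is trivial on $C$. Descend $\gamma$ to a finite extension $k'$ of $k$. Then $\gamma^*\cU_U$ is pulled back from $\Spec k'$. So the $p$-adic valuations of the eigenvalues of Frobenius, divided by the degree of the point, are the same at all closed points of $C$. The same holds for $\cE_U$, and for its constant twist $(M_U,\psi_U)$. By \eqref{unit}, the section $\gamma^*h_U$ vanishes everywhere or nowhere. This completes the proof of Theorem \ref{Hasse}. \qed

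\subsection{Applications}

\begin{cor}\label{discrete}
Let $\cR$ be a finite subset of $\bigcup_r\cR_r$ which is stable under $\Aut(\bC)$. Then $\bigoplus_{U\in\cR}U$ has discrete monodromy.
\end{cor}

\begin{proof}
The traces of the monodromy of $U\in\cR$ have finite orbits under $\Aut(\bC)$, so they are algebraic. They are algebraic integers by Theorem \ref{Hasse}, applied to all $\iota$. Hence $t=\sum_U\tr_U$ takes values in $\bZ$ on $\pi_1(X)$.

The $U$ are irreducible and pairwise non-isomorphic, so the monodromy group spans the algebra $B=\prod_U\End(U_x)$. Choose a basis $g_1,\dots,g_d$ of $B$ inside this group. The map $b\mapsto(t(bg_i))_i$ is a linear isomorphism $B\to\bC^d$, and it sends the monodromy group into $\bZ^d$.
\end{proof}

The \emph{Griffiths line bundle} of $U\in\cR_r$ is $\lambda_U=\bigotimes_{j\geq1}\det\Fil^j$. Its Chern form $\omega_U$ for the Hodge metric is semipositive. The kernel of $\omega_U$ is the kernel of the differential of the period map \cite[Proposition 7.15]{Gri}.

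\begin{lem}\label{Griffiths}
Let $U\in\cR_r$. Assume that its algebraic monodromy group is connected and semisimple, and that the image of $N$ is Zariski-dense in it. Then there exist $r'$ and $U'\in\cR_{r'}$ such that $Q_{U'}\simeq\lambda_U^{-1}$.
\end{lem}

\begin{proof}
Let $d_j$ be the rank of $M_U/\Fil^j$. The lowest graded piece of the variation $\bigotimes_{j\geq1}\bigwedge^{d_j}U$ is the line bundle $\bigotimes_j\det(M_U/\Fil^j)=\lambda_U^{-1}$. This variation is a direct sum of subvariations with irreducible underlying local systems \cite[Proposition 1.13]{Del}. Let $U'$ be the summand to which the lowest piece belongs. It is an irreducible representation of the algebraic monodromy group of $U$. So it has trivial determinant and is irreducible on $Z$.
\end{proof}

\section{Construction of a big divisor}

\begin{thm}\label{big divisor}
Let $X$ be a smooth complex projective variety of dimension $n>0$ with a big local system $\cL$. After replacing $X$ by a finite \'etale cover, and then by the modification of Proposition \ref{fibration}, there exist
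\begin{itemize}
\item a line bundle $D$ with $c_1(D)\in W_X$,
\item local systems $U_1,\dots,U_m\in\bigcup_r\cR_r$ such that each $Q_{U_i}$ has rank one, and
\item an integer $e>0$,
\end{itemize}
such that $D\otimes\bigotimes_iQ_{U_i}^{-e}$ is big.
\end{thm}

\begin{proof}
Let $V$ be the semisimplification of $\cL$ and $\rho$ its monodromy representation. By Selberg's lemma, after a finite \'etale cover the image of $\rho$ is torsion-free and its Zariski closure $G$ is connected and reductive. We then apply Proposition \ref{fibration} and use its notation. The pull-back of $\cL$ is still big. Let $\Xi$ be a countable union of proper closed subvarieties containing all $\cL$-small curves.

\smallskip
\emph{Step 1: choice of the local systems.} Let $H$ be the Zariski closure of $\rho(N)$. It is normal in $G$. The powers of a character of $G$ have finitely many restrictions to $Z$, so $H$ has finite image in $G/[G,G]$. Its image in each simple factor of the adjoint group of $G$ is trivial or full. Let $G_1,\dots,G_d$ be the factors in which it is full. Then $H\to\prod_iG_i$ has finite kernel.

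Let $\cR$ be the set of $\Aut(\bC)$-conjugates of the local systems defined by the representations $\mathrm{Lie}\,G_i$. It is a finite subset of $\bigcup_r\cR_r$, possibly empty, and its elements satisfy the hypotheses of Lemma \ref{Griffiths}. Let $U_1,\dots,U_m$ be the local systems that this lemma attaches to them. The form
\[
\eta=\omega+\sum_{U\in\cR}\omega_U
\]
is closed and semipositive, and its class is $[\omega]-\sum_ic_1(Q_{U_i})$.

\smallskip
\emph{Step 2: the form $\eta$ is positive definite at some point.} Let $\cD$ be the product of the period domains of the $U\in\cR$, and let $\Gamma$ be the monodromy group of their sum. By Corollary \ref{discrete}, it acts properly discontinuously on $\cD$. So there is a period map $\wp\colon X\to\Gamma\backslash\cD$.

Choose $x_0\in\Omega\setminus\Xi$, lying over $T^\circ$, at which the pair formed by $\sigma$ and a local lift of $\wp$ has maximal rank. Let $Y_0$ be the irreducible component through $x_0$ of the fibre of $(\sigma,\wp)$. It is a projective variety. Near $x_0$ it is smooth, with tangent space $\ker d\sigma\cap\bigcap_U\ker\omega_U$. Let $f\colon Y\to Y_0\subset X$ be a desingularization which is an isomorphism near $x_0$.

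The group $\rho(\pi_1(Y))$ lies in $H$. Its image in $\Gamma$ fixes a point of $\cD$, so it is finite. Hence $\rho(\pi_1(Y))$ has finite image in $\prod_iG_i$, and it is finite by Step 1. As it is torsion-free, $f^*V$ is trivial.

Let $g\colon Y\to A$ be the morphism to the quotient of the Albanese variety defined by the Hodge structure $P_Y$ of Lemma \ref{P_Y}. We claim that $g$ is generically finite onto its image. If not, $g$ contracts a curve through $x_0$. Since $f^*\End V$ is trivial, the definition of $P_Y$ shows that all of $\HH^1(X,\End V)$ restricts to zero on this curve. By Lemma \ref{unipotent}, the local system $\cL$ is trivial on it. This contradicts $x_0\notin\Xi$.

So there is a point $x\in Y_0\cap\Omega$, close to $x_0$, at which the holomorphic forms of $P_Y$ span the cotangent space of $Y_0$. Let $v\in\ker\eta_x$. Then $v$ lies in $\ker\omega$ and in every $\ker\omega_U$. By Proposition \ref{fibration}, it lies in $\ker d\sigma$, so it is tangent to $Y_0$, and it lies in every $\ker\omega_\alpha$. By Lemma \ref{P_Y}, the holomorphic forms of $P_Y$ vanish on $v$. Hence $v=0$.

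It follows that $[\eta]^n>0$.

\smallskip
\emph{Step 3: passage to an algebraic class.} Write $\HH^2(X,\bQ)=\NS_\bQ\oplus E$, where $E$ is the sum of the simple sub-Hodge structures not isomorphic to $\bQ(-1)$. The classes in $E$ have degree zero on all curves. By Proposition \ref{W Hodge}, the projection to $\NS_\bC$ preserves $W_X$. So the projection of $[\eta]$ is
\[
\eta'=\omega'-\sum_ic_1(Q_{U_i}),\qquad\omega'\in W_X\cap\NS_\bR.
\]
It has the same degree as $\eta$ on every curve, so it is nef.

Let $\kappa$ be an ample class and $\varepsilon>0$. The classes $\eta_\varepsilon=[\eta]+\varepsilon\kappa$ and $\eta'_\varepsilon=\eta'+\varepsilon\kappa$ are K\"ahler, and $(\eta'_\varepsilon)^{n-1}$ is a real combination of classes of curves. The Khovanskii--Teissier inequality gives
\[
(\eta'_\varepsilon)^n=(\eta'_\varepsilon)^{n-1}\cdot\eta_\varepsilon\geq\big((\eta'_\varepsilon)^n\big)^{\frac{n-1}{n}}\big(\eta_\varepsilon^n\big)^{\frac1n},
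\]
that is, $(\eta'_\varepsilon)^n\geq\eta_\varepsilon^n$. Letting $\varepsilon\to0$, we get $(\eta')^n>0$. So $\eta'$ is big. The big cone is open and $W_X\cap\NS_\bR$ is defined over $\bQ$. We conclude by replacing $\omega'$ with a nearby rational class of this subspace and clearing denominators.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{general}}

\subsection{The case of a big local system}

We prove Theorem \ref{main}. By Lemma \ref{push}, applied to the reductions, we may replace $X$ by a finite \'etale cover or by a birational modification. So we may assume that $X$ satisfies the conclusion of Theorem \ref{big divisor}. By Kodaira's lemma, there are an integer $a>0$, an ample line bundle $A$ and an effective divisor $E$ such that
\begin{equation}\label{Kodaira}
\Big(D\otimes\bigotimes_iQ_{U_i}^{-e}\Big)^{\otimes a}\simeq A\otimes\cO_X(E).
\end{equation}
For almost all $s$ this isomorphism persists on $X_{\bar s}$, with $A$ ample and $E_{\bar s}$ an effective divisor.

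Take $\cM$ and $\iota$ as in Lemma \ref{degree zero}. Let $\cM'$ be the direct sum of $\cM$ and of all the elements of the sets $\cR_r$ that contain some $U_i$. It is $\iota$-integral by Theorem \ref{Hasse}. For almost all $s$, set $\cF_s=\cM'_s$, and let $h_i$ be the section that Theorem \ref{Hasse} attaches to $U_i$. Put
\[
B_s=E_{\bar s}\cup\bigcup_i\{h_i=0\}.
\]

Suppose that $C$ is an $\cF_s$-small curve not contained in $B_s$. The bundle $D$ has degree zero on $C$ by Lemma \ref{degree zero}. Each $h_i$ is nowhere zero on $C$, so each $Q_{U_i}$ has degree zero as well. But the right-hand side of \eqref{Kodaira} has positive degree on $C$. This contradiction proves the first assertion. The second follows, since $\bP^1$ is simply connected and the rational curves of a uniruled variety are Zariski-dense. \qed

\begin{rem}
The conclusion persists over every algebraically closed extension of the residue field of $\bar s$. Indeed, a small curve not contained in $B_s$ spreads out to a smooth projective family, whose general closed member is again small and not contained in $B_s$. Thus $X_{\bar s}$ has generically large algebraic fundamental group in the sense of \cite{Kol93}.
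\end{rem}

\subsection{The general case}\label{general case}

We recall the theorem of Campana and Koll\'ar \cite{Cam94,Kol93}, applied to the kernel of a monodromy representation. For a complex local system $\cL$ on $X$, there is a dominant rational map $\sh_\cL\colon X\dashrightarrow\Sh_\cL$ to a projective variety with the following properties. It restricts to a smooth proper morphism with connected fibres $X^\circ\to\Sh_\cL^\circ$ between smooth dense open subsets. The local system $\cL$ has finite monodromy on these fibres. Finally, there is a countable union $\Xi$ of proper closed subvarieties such that every $\cL$-small curve not contained in $\Xi$ lies in one of these fibres.

Choose $\cL$ such that $\dim\Sh_\cL$ is maximal. For any other $\cL'$, a very general fibre of $\sh_{\cL\oplus\cL'}$ is contained in a fibre of $\sh_\cL$, and the two are equal by maximality. So every complex local system has finite monodromy on one fibre of $X^\circ\to\Sh_\cL^\circ$, and hence on all of them. The map $\sh=\sh_\cL$ is the linear Shafarevich map.

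\begin{proof}[Proof of Theorem \ref{general}]
Spread out $X^\circ\to\Sh^\circ$ to a smooth proper morphism with geometrically connected fibres, between smooth $R$-schemes with geometrically connected fibres. We will choose $O_s$ inside $X^\circ_{\bar s}$.

\smallskip
$1\Rightarrow2$. A lisse sheaf on $X_{\bar s}$ extends to $\cX_{R_{\bar s}}$, and it has finite monodromy on the complex fibres of $\sh$. Over $R_{\bar s}$, the image of the fundamental group of any geometric fibre of $X^\circ\to\Sh^\circ$ is the kernel of the map from the fundamental group of the source to that of the target \cite[X, 1.4]{SGA1}. So the monodromy is also finite on the fibres in characteristic $p$.

\smallskip
$2\Rightarrow1$. We may assume that $\dim\Sh>0$. Take a finite \'etale cover of $X$ on which $\cL$ has torsion-free monodromy. By Stein factorization and resolution of singularities, there is a modification $X'$ of this cover with a fibration $g\colon X'\to T$, where $X'$ and $T$ are smooth projective and $T$ has a generically finite morphism to $\Sh$ compatible with $\sh$. Let $\pi\colon X'\to X$ be the projection.

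The local system $\pi^*\cL$ is trivial on the general fibre of $g$. So, over a dense open subset of $T$, it is the pull-back of a local system $\cN$. Every prime divisor $\Delta$ of $T$ is dominated by a prime divisor of $X'$. A small loop around the latter is trivial in $X'$, and maps to a positive power of a small loop around $\Delta$. So the monodromy of $\cN$ around $\Delta$ has finite order, and is therefore trivial. Hence $\cN$ extends to $T$, and $g^*\cN\simeq\pi^*\cL$.

The local system $\cN$ is big. Indeed, an $\cN$-small curve through a very general point of $T$ is dominated by a curve through a very general point of $X'$. The image of the latter in $X$ would be an $\cL$-small curve, not contained in $\Xi$ and not contracted by $\sh$.

For almost all $s$, Theorem \ref{main} gives a sheaf $\cF_s$ and a proper closed subset $B_s$ of $T_{\bar s}$. Put $O_s=X^\circ_{\bar s}\setminus\pi(g^{-1}(B_s))$. Let $C$ be a curve meeting $O_s$ which is small for the lisse sheaf $\pi_*g^*\cF_s$. By Lemma \ref{push}, it is dominated by a $g^*\cF_s$-small curve $C'$. The image $g(C')$ is not contained in $B_s$, so it is a point. Hence $\sh$ contracts $C$.
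\end{proof}

\section{Examples}

Good reduction alone is not enough in Theorems \ref{main} and \ref{general}. For $p=3$, the special fibre below is one of the quasi-hyperelliptic surfaces of Bombieri and Mumford \cite{BM}.

\begin{prop}\label{example}
Let $p$ be an odd prime and let $O\subset\bC$ be a strict henselization of $\bZ_{(p)}$. There is a smooth projective surface $\cX$ over $O$ whose special fibre is uniruled, and whose complex fibre carries a local system without small curves.
\end{prop}

\begin{proof}
Let $E$ be an elliptic curve over $O$ with ordinary reduction, so that $\mu_p\subset E$. Let $C\subset\bP^2_O$ be the curve $z^p=f(x,y)$, where $f$ is a form of degree $p$ with separable reduction. Let $\mu_p$ act on $z$, and set $\cX=(E\times C)/\mu_p$. The action is free, so $\cX$ is flat and projective over $O$.

Locally on $E'=E/\mu_p$, the torsor $E\to E'$ has an equation $u^p=t$. Here $t$ is a unit, and we choose $u$ of weight opposite to that of $z$. As $E$ is smooth, $dt$ vanishes nowhere on the special fibre. Over $E'\times\bP^1$, the scheme $\cX$ has local equation $v^p=tf$, where $v=uz$. On the special fibre the form $d(tf)=f\,dt+t\,df$ vanishes nowhere, because $f$ is separable. So $\cX$ is smooth over $O$.

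The special fibre of $C$ is integral and purely inseparable over $\bP^1$, hence rational. So the special fibre of $\cX$ is uniruled. The complex fibre has the finite \'etale cover $E_\bC\times C_\bC$, a product of smooth curves of positive genus. The direct image of a faithful representation of $\HH_1(E_\bC\times C_\bC,\bZ)$ has no small curve.
\end{proof}

\begin{rem}\label{quaternionic}
One cannot take $B_s=\emptyset$ in Theorem \ref{main}, even when the given local system has no small curve at all. Consider a compact Shimura surface attached to a totally indefinite quaternion algebra over a real quadratic field. Its reductions at almost all inert primes contain supersingular rational curves \cite{TX}.
\end{rem}

\end{document}
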